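\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center} Cutoff for the card shuffles defined by expanding maps
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

2020 AMS Primary Subject Classifications: 60C05, 37E05, 37C30

\begin{abstract} Applying an interval map $t$ times to $n$ random
points rearranges them and so produces a random permutation. For the
doubling map this is the outcome of $t$ riffle shuffles. We prove that
for every smooth, mixing, expanding Markov map the permutation becomes
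uniform abruptly: there is a cutoff in total variation at a time of
order $\log n$. For maps with increasing branches and no large Ruelle
resonance, the cutoff time is expressed through the pressure function.
This extends the theorems of Bayer--Diaconis and Sellke to nonlinear
maps. Large resonances give a new obstruction to mixing. For maps of
constant slope $s$ which are increasing or continuous, the cutoff time
is always found explicitly. It is at most $\frac32 \log_s n$ exactly
when the zeta function of the map satisfies the Riemann hypothesis.
\end{abstract}

\section{Introduction}

Bayer and Diaconis \cite{BD} proved that a deck of $n$ cards stays far
from random until it has been riffle shuffled about $\frac32\log_2 n$
times, and is close to random immediately afterwards. Such a transition
is called a cutoff. They also gave a geometric description of the
shuffle. One drops $n$ independent uniform points in $[0,1]$, applies
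$x\mapsto 2x$ mod $1$, and records how the points have been reordered.
Applying the map $t$ times gives $t$ shuffles.

Any measure preserving interval map $T$ shuffles cards in the same way.
Lalley \cite{La1} introduced shuffles of this kind and related their
cycle structure to the dynamics of the map, generalizing work of
Diaconis, McGrath, and Pitman \cite{DMP}. Fulman \cite{F} showed that
the map $x\mapsto 2|x|-1$ gives the type $C$ shuffles of Cellini's
descent algebra, and connected them with unimodal permutations and
semisimple conjugacy classes. These papers concern cycles. The present
paper treats the Bayer--Diaconis question: how many iterations of $T$
are needed to randomize the whole deck?

To our knowledge an answer has been available only for certain maps
whose branches are linear and onto. Increasing branches give the biased
riffle shuffles. Their cutoff time was conjectured by Lalley \cite{La2}
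and established by Sellke \cite{Se}, and the paper \cite{SSW} extends
this to other laws for the cut. The full tent map gives the shelf
shuffles of \cite{DFH}, for which Chen and Ottolini \cite{CO} found a
cutoff at $\frac54\log_2 n$ (an asymmetric variant is studied in
\cite{Tr}). For linear maps with onto branches, the successive symbols
in the itinerary of a point are independent. For other maps this fails.
The law at time $t$ need not be a convolution power, and every card
retains some memory of where it started.

Our main result, Theorem \ref{cutoff}, is that every smooth expanding
Markov map which is mixing has a cutoff. The branches may be nonlinear,
need not be onto, and may have either orientation. Theorems
\ref{increasing} and \ref{slope} locate the cutoff. The Lalley--Sellke
formula persists for increasing maps, with the pressure function in
place of R\'enyi entropies, provided the resonances of the transfer
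operator obey a square root bound. Larger resonances can delay the
cutoff by an arbitrarily large factor. In constant slope the square
root bound is the Riemann hypothesis for the zeta function of the map.
This recalls the theorem of Lubetzky and Peres \cite{LP} that random
walk on a Ramanujan graph mixes as fast as possible, though here the
spectral condition is also necessary. We do not obtain a closed formula
for the cutoff time of every map; the remaining cases are listed in
Section \ref{results}.

Cutoff is proved without computing when it occurs. Section
\ref{background} reviews transfer operators, and Section \ref{results}
states the theorems. Section \ref{second} bounds the distance to
uniformity by a norm $\cN$. Section \ref{few} shows that $\cN$ is
governed by correlations among boundedly many cards, which decay
geometrically. Section \ref{detect} shows that a large value of $\cN$
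can be detected from the permutation, and deduces Theorem
\ref{cutoff}. Section \ref{locate} estimates $\cN$.

Several ideas are borrowed. The use of two independent copies of a
hidden structure, each required to be sparse, follows Sellke \cite{Se};
see also \cite{MP}. The John--Nirenberg inequality takes the place of
the argument by Portenko's lemma used for nonnegative sums in
\cite{SSW}. The obstructions from long runs and from tied pairs of
cards are due to Lalley \cite{La2}.

\section{Background} \label{background}

By a {\it smooth expanding map} we mean a map $T$ of $[0,1]$, together
with a partition into intervals $P_1,\dots,P_m$, with the following
properties.
\begin{enumerate}
\item The restriction of $T$ to the interior of $P_i$ extends to a
$C^\infty$ diffeomorphism of $\overline{P_i}$ onto a union of intervals
$\overline{P_j}$.
\item Some power of the resulting transition matrix has positive
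entries.
\item Some iterate of $T$ has derivative at least $2$ in absolute
value.
\end{enumerate}
The standard facts recalled below can be found in \cite{Ba} and
\cite{Bo}. There is a unique absolutely continuous invariant
probability measure, and its density is smooth and positive on each
$\overline{P_i}$. The points will be drawn from this measure.
Conjugating by its distribution function changes no permutation, and
preserves the three properties once the partition is refined by its
preimage. So we assume that $T$ preserves Lebesgue measure.

A {\it cylinder} of depth $j=j(v)$ is a nonempty interval $v=P_{i_0}\cap
T^{-1}P_{i_1}\cap\dots\cap T^{-j}P_{i_j}$. Its length is written $|v|$.
The inverse branch $h_v:P_{i_j}\to v$ of $T^j$ satisfies
\begin{equation} \label{distort}
|h_v'|\geq C^{-1}|v|, \qquad |h_v^{(r)}|\leq C_r|v| \quad (r\geq1).
\end{equation}
Define
\[ \psi(p)=-\lim_{j\to\infty}\frac1j\log\sum_{j(v)=j}|v|^p, \qquad
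\chi=-\lim_{j\to\infty}\frac1j\log\max_{j(v)=j}|v|. \]
Thus $-\psi(p)$ is the pressure of $-p\log|T'|$. The function $\psi$ is
concave and strictly increasing, with $\psi(1)=0$ and
$(p-1)\chi\leq\psi(p)\leq p\chi$ for $p\geq 1$. The existence of Gibbs
measures implies that whenever a cylinder $V$ is partitioned into
cylinders $v$,
\begin{equation} \label{gibbs}
\sum_v |v|^pe^{\psi(p)j(v)}\asymp |V|^pe^{\psi(p)j(V)}.
\end{equation}

The transfer operator $L$ sends the density of $x$ to the density of
$Tx$. We also write $L$ for its $k$-fold tensor power. Divide $[0,1]^k$
into {\it chambers} according to the relative order of the coordinates
and the $P_i$ containing each coordinate. Let $\cB_k^r$ consist of the
functions which are $C^r$ up to the boundary on each chamber. A product
of inverse branches maps chambers into chambers, so $L$ acts on
$\cB_k^r$. By (\ref{distort}),
\[ \|L^jf\|_{C^r}\leq C\max_{j(v)=j}|v|^r\,\|f\|_{C^r}
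+C\|f\|_{C^{r-1}}. \]
The inclusion of $\cB_k^r$ in $\cB_k^{r-1}$ is compact. Hennion's
theorem \cite{He} therefore bounds the essential spectral radius of $L$
on $\cB_k^r$ by $e^{-r\chi}$.

Let $\rho$ be the spectral radius of $L$ on the mean zero functions in
$\cB_1^1$. The Ruelle--Perron--Frobenius theorem gives $\rho<1$. If
$\rho>e^{-\chi}$, then $\rho$ is the modulus of an eigenvalue, the
leading {\it Ruelle resonance}.

Put $\phi_0=1$ and $\phi_i(y)=\sqrt2\cos(\pi iy)$. Let $\Pi_D$ be the
orthogonal projection of $L^2([0,1]^k)$ onto the span of the products
of $\phi_0,\dots,\phi_D$.

\begin{lemma} \label{transfer} There is $\omega<1$, depending only on
$T$, for which the following hold for every $k$.
\begin{enumerate}
\item If $f\in\cB_k^1$, then $\|L^jf-\int f\|_\infty\leq
C_k\,\omega^j\|f\|_{C^1}$.
\item For each $\beta>0$ there are $r,D,C$ such that all mean zero
$f\in\cB_k^r$ satisfy
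\[ \|L^{j+i}f\|_\infty\leq C\omega^i\left(\|\Pi_DL^jf\|_2
+\beta^j\|f\|_{C^r}\right) \qquad (i,j\geq0). \]
\end{enumerate}
\end{lemma}

\begin{proof} Let $\omega_1<1$ be a rate which works in part 1 for
$k=1$ and also bounds the decay of cylinder lengths. Cut $[0,1]^k$ into
products $Q$ of cylinders of depth $\lfloor j/2\rfloor$. Then
$L^j1_Q=|Q|(1+O(\omega_1^{j/2}))$. If the factors of $Q$ are distinct,
$f$ is within $O(\omega_1^{j/2})\|f\|_{C^1}$ of a constant on $Q$. The
other $Q$ have total volume $O(\omega_1^{j/2})$. Since $L$ is positive,
part 1 holds with $\omega=\sqrt{\omega_1}$.

For part 2 choose $r$ with $e^{-r\chi}<\beta$. Then $f=f_1+f_2$, where
$f_1$ lies in a fixed finite dimensional invariant subspace and
$\|L^jf_2\|_{C^r}\leq C\beta^j\|f\|_{C^r}$. For large $D$ the map
$\Pi_D$ is injective on this subspace. Hence $\|L^jf\|_{C^r}\leq
C(\|\Pi_DL^jf\|_2+\beta^j\|f\|_{C^r})$. Now apply part 1. \end{proof}

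We will use three tools from probability. First, a square integrable
density $f$ on a cube has an orthogonal (Hoeffding) decomposition
$f=\sum_Af_A$ with $f_\emptyset=1$. The {\it component} $f_A$ depends
only on the variables in $A$ and has mean zero in each of them. Second,
martingale differences satisfy $\|\sum d_i\|_p^2\leq
(p-1)\sum\|d_i\|_p^2$ for $p\geq2$ \cite{Ri}.

The third is the John--Nirenberg inequality \cite{Ga}. Let
$Q_1,Q_2,\dots$ be adapted to a filtration $\mathcal G_a$ and
eventually zero. Suppose that $\E(|Q_a+\dots+Q_b|\mid\mathcal
G_a)\leq\beta$ for all $a\leq b$. Then, with $C$ an absolute constant,
\begin{equation} \label{JN}
\PP\Big(\Big|\sum_aQ_a\Big|>u\Big)\leq Ce^{-u/(C\beta)}.
\end{equation}

\section{Main Results} \label{results}

Let $x_1<\dots<x_n$ be $n$ independent uniform points in increasing
order. Let $\pi_t(a)$ be the rank of $T^tx_a$ among
$T^tx_1,\dots,T^tx_n$. Write $d_n(t)$ for the total variation distance
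between the law of $\pi_t$ and the uniform law on $S_n$. Let $t_n$ be
the least $t$ with $d_n(t)\leq 1/2$.

\begin{theorem} \label{cutoff} For every smooth expanding map, $t_n$
has order $\log n$, and for all $\eps>0$
\[ \lim_{n\to\infty}\ \inf_{t\leq(1-\eps)t_n}d_n(t)=1, \qquad
\lim_{n\to\infty}\ \sup_{t\geq(1+\eps)t_n}d_n(t)=0. \]
\end{theorem}

Call $T$ {\it increasing} if all of its branches are increasing. For
$0<\lambda<1$ define $q$ and $\theta$ by
\begin{equation} \label{qtheta}
\psi(q)=2\log(1/\lambda), \qquad \psi(\theta)=2\psi(q).
\end{equation}

\begin{theorem} \label{increasing} Let $T$ be increasing, and take
$\lambda=\max(\rho,e^{-\psi(2)/2})$.
\begin{enumerate}
\item If $\rho\leq e^{-\psi(2)/2}$, then $q=2$ and
\[ t_n\sim\max\left\{\frac1\chi,\ \frac{\theta+3}{4\psi(2)}\right\}
\log n. \]
\item If $\rho>e^{-\psi(2)/2}$, then $q<2$ and every limit point of
$t_n/\log n$ lies between
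\[ \max\left\{\frac1\chi,\frac{q+1}{2\psi(q)},
\frac{2q+\theta-1}{4\psi(q)}\right\} \quad\mbox{and}\quad
\max\left\{\frac1\chi,\frac{q+1}{2\psi(q)},
\frac{q+\theta+1}{4\psi(q)}\right\}. \]
These numbers agree when $\theta\leq q+1$.
\end{enumerate}
\end{theorem}

Say that $T$ has {\it constant slope} $s$ if $|T'|=s$ before the
conjugation of Section \ref{background}. The transition matrix $\Gamma$
then has the simple eigenvalue $s$. Let $\kappa\in[0,1)$ be least such
that all other eigenvalues have modulus at most $s^\kappa$. The zeta
function of the associated shift is $1/\det(1-s^{-z}\Gamma)$. The
condition $\kappa\leq1/2$ is its Riemann hypothesis: there are no poles
with real part strictly between $1/2$ and $1$.

\begin{theorem} \label{slope} Let $T$ have constant slope $s$. Then
\[ \lim_{n\to\infty}\frac{t_n}{\log_sn}=
\left\{\begin{array}{ll}
\displaystyle\max\left\{\frac32,\ \frac{2-\kappa}{2-2\kappa}\right\}
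& \mbox{if $T$ is increasing,}\\[3ex]
\displaystyle\max\left\{\frac{5-4\kappa}{4-4\kappa},\
\frac{2-\kappa}{2-2\kappa}\right\} & \mbox{if $T$ is continuous.}
\end{array}\right. \]
In both cases the limit is at most $3/2$ if and only if
$\kappa\leq1/2$. \end{theorem}

{\bf Remarks:} \begin{enumerate}

\item For onto, increasing, linear branches of lengths $p_i$, one has
$e^{-\psi(q)}=\sum p_i^q$ and $\rho=\sum p_i^2$. Part 1 of Theorem
\ref{increasing} is then Sellke's theorem \cite{Se}. For the full tent
map $\kappa=0$, and Theorem \ref{slope} recovers the constant $5/4$ of
\cite{CO}.

\item Let $T(x)=2x-\lfloor mx\rfloor/m$ mod $1$. This map has slope $2$
and preserves Lebesgue measure; the spectra of similar maps are studied
in \cite{BHZ}. It is Markov for the partition into $2m$ equal parts.
The nonzero eigenvalues of $\Gamma$ are the nonzero numbers $1+e^{2\pi
ij/m}$. For $m\geq4$ the cutoff is therefore at
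\[ \left(\frac12+\frac1{2\log_2\sec(\pi/m)}\right)\log_2n. \]
The constant is $3/2$ for $m=4$, is about $2.135$ for $m=5$, and tends
to infinity with $m$.

\item The function $d_n(t)$ is not known to be monotone. This is why
Theorem \ref{cutoff} is stated for whole ranges of $t$.
\end{enumerate}

{\bf Problem:} Determine the cutoff time in part 2 of Theorem
\ref{increasing} when $\theta>q+1$, and for the maps with decreasing
branches not covered by Theorem \ref{slope}. How wide is the cutoff
window?

\section{A Second Moment Bound} \label{second}

Fix a small $\eps>0$, let $n$ be large, and put
\[ j_0=\lceil(1/\chi+\eps)\log n\rceil,\qquad
t_0=j_0+\lceil\eps\log n\rceil. \]
Unless stated otherwise, $t\geq t_0$. From now on the domain of $T^t$
is dilated to $[0,n]$, and cylinders and their lengths are dilated with
it. Choose $0<c<\eps$ so that cylinders of depth $j_0$ have length at
most $n^{-3c}$ and $\omega^{t_0-j_0}\leq n^{-3c}$. Set
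\[ \delta=n^{-c},\quad \eta=c/100,\quad M=\lceil n^\eta\rceil,\quad
R=\lceil\log^2n\rceil, \]
\[ k_0=\lceil100/\eta\rceil,\quad K=k_0\lceil100/c\rceil. \]
Constants $C$ may depend on $T$ and $\eps$, but not on $n$ or $t$. We
write $X\lesssim Y$ for $X\leq(\log n)^CY$. An error is {\it
negligible} if it is $O(n^{-20})$.

Place cards $1,2,\dots$ at the points $x<z_1<z_2<\cdots$ of a rate one
Poisson process started at $x\geq0$, and write $\PP_x$ and $\E_x$
accordingly. The density of $z_a-x$ is
$\gamma_a(z)=e^{-z}z^{a-1}/(a-1)!$. A {\it window} is an interval
$W\subseteq[0,n]$ which is a union of cylinders of depth $j_0$. Given
$W$, card $a$ receives the {\it value} $y_a=T^t(z_a/n)$ if $z_a\in W$,
and an independent uniform value otherwise. The original model is
recovered by taking $x=0$ and $W=[0,n]$, and conditioning on exactly
$n$ cards in $[0,n]$.

Let $F_{J,k}$ be the joint density of the values of $k$ independent
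uniform points of an interval $J$, listed in order of position.

\begin{lemma} \label{local} The following hold uniformly in $W$.
\begin{enumerate}
\item If $|J|\geq\delta$ and $k\leq k_0$, then
$\|F_{J,k}-1\|_\infty\leq\delta$.
\item Let $1/R\leq|I|\leq2/R$ and $b\leq R$. Cut $I$ into $M$ equal
parts $J$. Then
\[ \|F_{I,b}-1\|_2\lesssim\sum_J\sum_{k=1}^{k_0}M^{-k}\|F_{J,k}-1\|_2
+n^{-90}\lesssim\delta. \]
\item A tensor product of such $F_{I,b}$, in at most $3R$ variables, is
uniformly within $n^{-80}$ of a sum of functions of at most $K$
variables.
\end{enumerate}
\end{lemma}

\begin{proof} Extend the cylinders of depth $j_0$ to a partition of
$[0,\infty)$ into intervals of length at most $n^{-3c}$. With
probability $1-O(n^{-2c})$, the $k$ points fall in distinct parts
contained in $J$. Given these parts, the density is a product of
factors $1+O(n^{-3c})$. The other products of parts meeting $J^k$ have
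total volume $O(n^{-2c})|J|^k$. By (\ref{distort}) they contribute
$O(n^{-2c})$ in the uniform norm. This proves part 1. Since sorting
multiplies a density by at most $k!$, it also gives $F_{J,k}\leq
k!\,2^k$ for all $k$.

Next, $F_{I,b}=\E\bigotimes_JF_{J,k_J}$, where the occupation numbers
$k_J$ are multinomial. Any specified values of some of the $k_J$ have
probability at most $\prod(R/M)^{k_J}/k_J!$. Replace each factor with
$k_J>k_0$ by $1$. The uniform error is at most
\[ 4\Big[\Big(1+\sum_{k>k_0}(2R/M)^k\Big)^M-1\Big]\leq n^{-90}. \]
What remains is a mixture of products of at most $R$ factors $1+g$.
Each $g$ involves at most $k_0$ variables and has
$\|g\|_\infty\leq\delta$. Since $\|\prod(1+g)-1\|_2\leq2\sum\|g\|_2$,
part 2 follows. For part 3, expand the product and discard the terms
with more than $\lceil100/c\rceil$ factors $g$. \end{proof}

Starting at $x$, cut the half line into {\it cells}. Their lengths are
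independent, uniform on $[1/R,2/R]$, and independent of the cards. The
cards in a cell form a {\it block}, which is {\it large} if it has more
than $R$ cards. Let $S$ record the cells and the number of cards in
each. Given $S$, the values have density $f_S=\bigotimes F_{I,b}$.
Denote its components by $\zeta_A$, and define
\[ \zeta_a=\big(\zeta_A:\ a\in A\subseteq[a,a+R)\big),\qquad
e_a=\sum\|F_{I,b}-1\|_2^2. \]
The sum is over the blocks meeting $[a,a+R)$. If one of these blocks is
large, we instead set $\zeta_a=0$ and $e_a=0$. By measuring labels from
$a$, we regard all the $\zeta_a$ as vectors in one Hilbert space.

Orthogonality gives $\|\zeta_a\|^2\leq\exp(e_a)-1$. The sets $A$ which
meet more than one block contribute at most $\exp(e_a)-1-e_a$. Hence
\begin{equation} \label{size}
\|\zeta_a\|^2\leq2e_a\lesssim\delta^2,\qquad
\sum_{A\ {\rm meeting\ several\ blocks}}\|\zeta_A\|_2^2\leq e_a^2,
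\end{equation}
where the sum runs over the entries of $\zeta_a$. Both $\zeta_a$ and
$e_a$ vanish unless $z_a\leq n+1$. For $a>3n$ this has probability at
most $e^{-a/20}$, so these labels contribute negligibly to all sums
below. The chance that a large block meets $[1,5n]$ is smaller than any
power of $1/n$.

For a sequence of Hilbert space valued random variables, put
\[ N(X)=\sup_x\Big(\sum_{a,b}\|\E_xX_a\otimes X_b\|^2\Big)^{1/4}
=\sup_x\Big(\E_x\Big(\sum_a\langle X_a,X'_a\rangle\Big)^2\Big)^{1/4}.
\]
Here $X'$ is an independent copy of $X$. For fixed $x$, the expression
is the Schatten $4$-norm of the operator $(c_a)\mapsto\sum\langle
c_a,X_a\rangle$. Thus $N$ satisfies the triangle inequality, and
\begin{equation} \label{schatten}
\sup_x\sum_a\|\E_xX_a\|^2\leq N(X)^2\leq\sup_x\sum_a\E_x\|X_a\|^2.
\end{equation}
The quantity which will govern mixing is
\[ \cN_t(W)=N(\zeta)+\Delta^{1/4},\qquad\mbox{where}\quad
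\Delta=\sup_x\sum_a(\E_xe_a)^2. \]
We abbreviate $\cN_t=\cN_t([0,n])$.

\begin{lemma} \label{tails} Let $X_a$ be a fixed function of
$(\zeta_a,e_a)$ which vanishes at $(0,0)$ and satisfies
$\|X_a\|\lesssim\delta$. Then $\sum_a\langle X_a,X'_a\rangle$ satisfies
(\ref{JN}) with $\beta=N(X)^2+\delta$. If the $X_a$ are nonnegative
numbers, one may instead take $\beta=\sup_x\sum_a(\E_xX_a)^2+\delta$.
\end{lemma}

\begin{proof} Let $\mathcal G_a$ reveal, in both copies, the cells and
their counts up to the cell of card $a+R-1$. Then $Q_a=\langle
X_a,X'_a\rangle$ is adapted. Let $b_0$ be the last label revealed in
either copy. If $a+2R\leq b\leq b_0$, then $b$ lies in a large block of
one copy, so $Q_b=0$. The terms with $a\leq b\leq b_0$ therefore total
at most $\delta$.

Beyond the revealed cells, the two copies are independent processes of
the original kind, with new starting points and shifted labels. So any
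partial sum of the terms with $b>b_0$ has conditional second moment
\[ \sum_{b,b'}\big\langle\E X_b\otimes X_{b'},\ \E X'_b\otimes
X'_{b'}\big\rangle\leq N(X)^4. \]
In the nonnegative case, apply Cauchy--Schwarz to the first moment
instead. \end{proof}

\begin{prop} \label{upper} If $\cN_t\leq n^{-\eta}$, then
$d_n(t)=o(1)$, uniformly in $t$. \end{prop}

\begin{proof} Take $x=0$. Let $G$ be the event that the following three
conditions hold.
\begin{enumerate}
\item The interval $[0,n]$ contains exactly $n$ cards.
\item The cell containing the point $n$ is empty.
\item Among any $R-1$ consecutive pairs $(a,a+1)$ with $a\leq2n$, fewer
than $R/3$ lie within a block.
\end{enumerate}
This event is determined by $S$. A pair within a block has spacing at
most $2/R$, so condition 3 fails with probability at most
$2n2^R(2/R)^{R/3}$. Hence $G$ has probability $1-o(1)$ given condition
1, and $\PP(G)\asymp n^{-1/2}$. It suffices to show that the density
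$\E(f_S\mid G)$ of $(y_1,\dots,y_n)$ has $L^2$ norm $1+o(1)$.

Let $S,S'$ be independent copies, both in $G$. Cut $\{1,\dots,n\}$
wherever both have a block boundary. By condition 3 the resulting
segments have fewer than $R$ elements. Both densities factor over the
segments, so
\[ \langle f_S,f_{S'}\rangle=\prod_{\rm segments}\Big(1+\sum_A
\langle\zeta_A,\zeta'_A\rangle\Big)\leq\exp\sum_{\rm segments}\sum_A
\langle\zeta_A,\zeta'_A\rangle, \]
where $A$ runs over the nonempty subsets of a segment. A set of
diameter less than $R$ which lies in no segment meets several blocks in
each copy. By (\ref{size}), it follows that $\langle
f_S,f_{S'}\rangle\leq e^Q$, where
\[ Q=\sum_a\langle\zeta_a,\zeta'_a\rangle+\sum_ae_ae'_a. \]
Lemma \ref{tails} gives $\PP(|Q|>u)\leq C\exp(-un^{2\eta}/C)$.
Conditioning both copies on $G$ multiplies this by $O(n)$. So the
conditional mean of $e^Q$ is at most $1+o(1)$. \end{proof}

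\section{Correlations of Boundedly Many Cards} \label{few}

From now on $f_A$ denotes the component of the density of $(y_a)_{a\in
A}$ under $\PP_x$, with no conditioning on $S$. Call a set of labels
{\it short} if it has diameter less than $R$ and at most $K$ elements.
Let $\cA$ consist of the following subsets of $[1,4n]$: the nonempty
short sets, and the unions $A\cup A'$ of two nonempty short sets with
$\min A'-\max A>R$. Define
\[ B_t(W)=\max_x\sum_{A\in\cA}\|f_A\|_\infty^2,\qquad
B'_t(W)=\max_x\sum_{A\in\cA}\|\Pi_Df_A\|_2^2. \]
Here $x$ runs over the endpoints of the cylinders of depth $j_0$ in
$W$.

\begin{lemma} \label{compare} For a suitable constant $D$, every window
satisfies
\begin{enumerate}
\item $B_{t+i}\leq C\omega^{2i}(B'_t+\delta)$ for all $i\geq0$;
\item $B'_t\leq\cN_t(W)^4+\cN_t(W)^2+\delta$;
\item $\cN_t(W)^4\leq n^{7\eta}B_t+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $A\in\cA$ have $k\leq2K$ elements. A card outside $W$
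has an independent uniform value, so only positions in $W^k$ contribute
to $f_A$. The density of the positions is a product of functions
$\gamma_g$ of the spacings. On the ordered region its derivatives of
each fixed order are bounded, since $\gamma_g'=\gamma_{g-1}-\gamma_g$
(with $\gamma_0=0$). The point $x$ and the ends of $W$ are endpoints of
cylinders of depth $j_0$, and these cylinders have length at most $1$.
By (\ref{distort}), the function $f_A$ computed at time $j_0$ lies in
$\cB_k^r$, with norm at most $C_rn^k$. At time $t$ it is replaced by
its image under $L^{t-j_0}$. Part 1 follows from Lemma \ref{transfer},
with $\beta$ so small that $\beta^{\eps\log n}\leq n^{-2K-20}$.

Sets more than $R$ apart can share a block only if it is large. Large
blocks have probability smaller than any power of $1/n$, while the
density of $k$ values is at most $(n+1)^k$. Hence for sets in $\cA$,
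\begin{equation} \label{factor}
f_A=\E_x\zeta_A,\qquad f_{A\cup A'}=\E_x\zeta_A\otimes\zeta_{A'},
\end{equation}
up to negligible errors in $L^2$. This remains true when $\zeta_A$ and
$\zeta_{A'}$ are read as entries of the truncated vectors $\zeta_a$.
Together with (\ref{schatten}), it gives part 2.

The proof of part 3 has three steps.

Step 1: We show that for every real $x\geq0$,
\begin{equation} \label{anystart}
\sum_{A\in\cA}\|f_A\|_\infty^2\leq C(B_t+\delta^2).
\end{equation}
If $x$ is to the right of $W$, the sum vanishes. If $x$ is to the left
of $W$, condition on the number of cards preceding $W$ and use
convexity. If $x\in W$, let $x'$ be the next endpoint of a cylinder of
depth $j_0$, and condition on the number $i$ of cards in $[x,x']$. On
this event their values have a subprobability density bounded by
$(C\delta)^i$. The later cards form an independent process started at
$x'$. Deleting the first $i$ labels and shifting takes a set in $\cA$
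to a set in $\cA$ or to the empty set. This operation is at most $2^i$
to one. So the square root of the sum is at most
$B_t^{1/2}+\sum_{i\geq1}(C\delta)^i(B_t^{1/2}+1)$, which proves
(\ref{anystart}).

Step 2: We bound $\Delta$ by letting actual cards play the role of cell
boundaries. Apart from the first cell, the pairs (left endpoint,
length) of the cells have intensity at most $2R^2$. The corresponding
intensity for their $M$ equal parts $J=[z,z+\ell]$ is at most
$2R^2M^2$. A cell with left endpoint $u$ is preceded by exactly $b-1$
cards with probability $\gamma_b(u-x)$. This is at most
$3\gamma_b(z-x)$ for any $z$ in the cell. The cell can then contribute
to $e_a$ only if $|b-a|<R$. Finally,
$M^{-2k}\lesssim\gamma_{2k+1}(\ell)$ for $k\leq k_0$. Part 2 of Lemma
\ref{local} and Cauchy--Schwarz now give
\begin{equation} \label{anchor}
\E_xe_a\lesssim\delta^21_{a\leq R}+n^{-90}+M^3\sum_{k\leq k_0}\
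\sum_{|b-a|<R}\E_x\big\|F_{[z_b,z_{b+2k+1}],k}-1\big\|_2^2.
\end{equation}

Write $F$ for the random density in the last term. Given $z_b$ and
$z_{b+2k+1}$, the $2k$ cards between them are independent uniform
points. Splitting them at random into two sets of size $k$ produces two
independent samples from $F$. Thus $\E_xF\otimes F$ is an average of
rearrangements of the density of $(y_{b+1},\dots,y_{b+2k})$. Therefore
\[ \big\|\E_x(F-1)\otimes(F-1)\big\|_\infty\leq
3\sum_{\emptyset\neq A\subseteq(b,b+2k]}\|f_A\|_\infty. \]
The left side is at least $\E_x\|F-1\|_2^2$. Indeed it bounds the mean
square of the average of $F-1$ over any subcube of $[0,1]^k$, and one
can refine a partition into subcubes. Combining this with
(\ref{anystart}) and (\ref{anchor}) gives $\Delta\lesssim
M^6(B_t+\delta^2)$.

Step 3: By (\ref{size}), $\|\E_x\zeta_a\otimes\zeta_b\|\leq
\E_xe_a+\E_xe_b$. So the terms of $N(\zeta)^4$ with $|a-b|<2R$ have sum
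$\lesssim\Delta$. In the other terms, the entries indexed by a set with
more than $K$ elements are negligible, by part 3 of Lemma \ref{local}.
The rest are bounded by (\ref{factor}) and (\ref{anystart}). Thus
$\cN_t(W)^4\lesssim M^6(B_t+\delta^2)$, which implies part 3.
\end{proof}

\section{Detection and the Proof of Cutoff} \label{detect}

A large value of $\cN_t$ concerns averages, which might be dominated by
rare events. To detect it with probability near one, we divide $[0,n]$
into many windows which act as independent trials.

\begin{lemma} \label{subadd} If $W$ and $W'$ are adjacent windows, then
\[ \cN_t(W\cup W')\leq\cN_t(W)+\cN_t(W')+1. \]
If $W$ is a single cylinder of depth $j_0$, then $\cN_t(W)\leq1$.
\end{lemma}

\begin{proof} Suppose that the cells of the cards in $[a,a+R)$ all lie
on one side of the common endpoint. Then $\zeta_a$ and $e_a$ for $W\cup
W'$ are the sums of those for $W$ and $W'$. Among the other labels,
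only $O(R)$ have nonzero $\zeta_a$ or $e_a$, because large blocks are
discarded. The first claim follows from (\ref{size}), (\ref{schatten}),
and the triangle inequalities for $N$ and $\Delta^{1/2}$. A single
cylinder meets at most two cells, so again only $O(R)$ labels
contribute. \end{proof}

Put $\xi=n^{C_0\eps}$. Here $C_0\geq1$ depends only on $T$, and is
chosen so that $m^{i+1}$ and $(\sup|T'|)^i$ are at most $\xi^{1/5}$ for
$i\leq4\eps\log n$.

\begin{prop} \label{lower} If $\cN_t\geq\xi^6$, then
$d_n(t-i)=1-o(1)$, uniformly in $t$ and in $0\leq i\leq4\eps\log n$.
\end{prop}

\begin{proof} Step 1: Construction of the statistics. Working from left
to right, add cylinders of depth $j_0$ to a window until its norm first
reaches $\xi$, and then begin a new window. By Lemma \ref{subadd}, this
produces at least $\lceil\xi^4\rceil$ disjoint windows with
$\xi\leq\cN_t(W)\leq\xi+2$. Keep that many, and fix one of them.

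Lemma \ref{compare} gives $B'_t(W)\geq\xi^3/C$. Let $x$ attain the
maximum in $B'_t(W)$. There are $\lesssim1$ ways to choose the shapes
of the short sets and the cosines attached to their elements. By the
pigeonhole principle there is a statistic
\[ \Phi=\sum_ac_au_a\quad\mbox{or}\quad\Phi=\sum_{a,b}c_{ab}u_av_b,
\qquad\sum c^2=1,\qquad\E_x\Phi\geq2\xi. \]
Here $u_a=\prod_{l\in A}\phi_{i_l}(y_{a+l})$, for a fixed short set $A$
with least element $0$ and fixed indices $1\leq i_l\leq D$. The $v_b$
have the same form. When $c_{ab}\neq0$, the labels of $v_b$ exceed
those of $u_a$ by more than $R$. We treat the bilinear case
$\Phi=u^\top cv$. The linear case follows by the same estimates with
one factor omitted.

Step 2: The second moment. Large blocks contribute negligibly. In their
absence, write $u=\bar u+\tilde u$ and $v=\bar v+\tilde v$, where the
bar denotes the mean given $S$. Then $\bar u_a$ and $\bar v_a$ are
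linear functionals of $\zeta_a$ of norm one. By Cauchy--Schwarz and
Lemma \ref{tails},
\[ \E_x(\bar u^\top c\bar v)^2\leq\Big(\E_x\Big(\sum_a\bar u_a\bar
u'_a\Big)^2\Big(\sum_b\bar v_b\bar v'_b\Big)^2\Big)^{1/2}\leq C\xi^4.
\]
Given $S$, variables whose indices differ by more than $2R$ involve
different blocks. Hence $\E_x(\tilde u^\top c\bar v)^2\lesssim
\E_x|c\bar v|^2\leq N(\zeta)^2$, and likewise for $\bar u^\top c\tilde
v$. Each term of $\tilde u^\top c\tilde v$ has conditional mean zero
and is correlated with $O(R^2)$ others. So $\E_x(\tilde u^\top c\tilde
v)^2\lesssim1$. Altogether $\E_x\Phi^2\leq\xi^5$.

Let $\Phi^{(k)}$ be obtained by deleting the terms which involve a
label greater than $k$. Take $k$ to be the number of cards between $x$
and the right end of $W$. Then $\Phi^{(k)}$ is the conditional mean of
$\Phi$ given the positions. So it has mean at least $2\xi$ and second
moment at most $\xi^5$. Consequently $\Phi^{(k)}\geq\xi$ with
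probability at least $\xi^{-3}$.

For a single Poisson process on $[0,n]$, these events are independent
across the windows. All of them fail with probability at most
$e^{-\xi}$. This remains $o(1)$ after conditioning on exactly $n$
cards.

Step 3: The test. Let $\mathcal T$ be the set of $\pi\in S_n$ for which
there is a $y\in[0,1]^n$ with two properties. First,
\[ \max_a|y_a-\pi(a)/n|\leq\xi^{1/4}n^{-1/2}. \]
Second, $\Phi^{(k)}(y_{a+1},\dots,y_{a+k})\geq\xi$ for one of our
statistics and some $a,k$. We claim that
\begin{equation} \label{null}
|\mathcal T|/n!\leq C\exp(-\xi^{1/2}/C).
\end{equation}

Realize a uniform $\pi$ as the ranks of independent uniform variables
$y^*_a$. Evaluated at $y^*$, the $u_a$ are bounded martingale
differences when ordered by their last labels. So are the $v_b$, and
$\Phi^{(k)}$ is a martingale transform of the $v_b$. Let $c$ now denote
the coefficient matrix of $\Phi^{(k)}$. The moment inequality of
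Section \ref{background} shows that $u^\top cv$, $|cv|$, and $|c^\top
u|$ have $L^p$ norms at most $Cp$. Outside an event of the probability
in (\ref{null}), they are therefore at most $\xi^{1/2}$ for all the
statistics and all $a,k$. By Hoeffding's inequality we may also assume
that $\max_a|y^*_a-\pi(a)/n|\leq\xi^{1/4}n^{-1/2}$.

Replacing $y^*$ by any $y$ with the first property now changes $u$ and
$v$ by at most $C\xi^{1/4}$ in Euclidean norm. Then $|\Phi^{(k)}|\leq
C\xi^{3/4}<\xi$. This proves (\ref{null}).

Step 4: Passing from time $t-i$ to time $t$. Suppose we are told how
many of the points $T^{t-i}x_a$ lie in each (undilated) cylinder of
depth $i$. A rank $r$ then determines such a cylinder. Take the point
of its closure nearest to $r/n$, and apply the corresponding branch of
$T^i$. Let $w\in S_n$ give the ranks of the $n$ numbers so obtained,
breaking ties in a fixed way. The number of possible $w$ is at most
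$(n+1)^{m^{i+1}}\leq\exp(\xi^{1/3})$.

At each time the unordered points are independent and uniform. So with
probability $1-o(1)$, at both times $t-i$ and $t$, the point of rank
$r$ is within $n^{-1/2}\log n$ of $r/n$ for all $r$. For the true
counts it follows that
\[ |T^tx_a-w(\pi_{t-i}(a))/n|\leq3\xi^{1/5}n^{-1/2}\log n
\qquad\mbox{for all }a. \]
By Step 2, $\pi_{t-i}$ lies in $\bigcup_ww^{-1}\mathcal T$ with
probability $1-o(1)$. By (\ref{null}), this set has uniform measure
$o(1)$. \end{proof}

\noindent{\sc Proof of Theorem \ref{cutoff}:} Let $t^*$ be the least
$t\geq t_0$ with $\cN_t<\xi^6$. Since $\cN_{t_0}\lesssim\sqrt n$, Lemma
\ref{compare} shows that $t^*=O(\log n)$. It also gives
\begin{equation} \label{after}
B_{t^*+i}([0,n])\leq C\omega^{2i}\xi^{24}.
\end{equation}
There is a constant $C_1$, depending only on $T$, such that the right
side is at most $n^{-\eps}$ for $i\geq C_1\eps\log n$. Part 3 of Lemma
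\ref{compare} then gives $\cN_{t^*+i}\leq n^{-\eta}$. By Proposition
\ref{upper}, $d_n(t)=o(1)$ for all $t\geq t^*+C_1\eps\log n$.

If $t\leq(1/\chi-\eps)\log n$, then $T^t$ is monotone on a cylinder of
dilated length at least $n^{\eps\chi/2}$. So with probability $1-o(1)$,
$\pi_t$ has a monotone run of length greater than $\log n$. A uniform
permutation has such a run with probability $o(1)$. Thus
$d_n(t)=1-o(1)$ for these $t$, and in particular for $t\leq
t_0-4\eps\log n$. If $t^*>t_0$, Proposition \ref{lower} extends this to
all $t<t^*$. In either case it holds for all $t\leq t^*-4\eps\log n$.

The whole transition therefore occurs in an interval of length
$(C_1+4)\eps\log n$, and
\begin{equation} \label{close}
|t_n-t^*|\leq(C_1+5)\eps\log n,\qquad t_n\geq(1/\chi-\eps)\log n.
\end{equation}
Since $\eps$ is arbitrary, the theorem follows. $\Box$

\section{Locating the Cutoff} \label{locate}

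Throughout this section $W=[0,n]$ and $t=O(\log n)$. For a function $g$
on $[0,n]$, push the measure $g\,dz$ forward by $z\mapsto T^t(z/n)$,
and let $Y(g)$ be the resulting density minus its mean. Write
$Y(J)=Y(1_J)$. If $\rho<\lambda<1$ and $j(v)\leq t$, then
(\ref{distort}) gives
\begin{equation} \label{basic}
\|Y(g1_v)\|_\infty\leq C|v|\lambda^{t-j(v)}
\big(\sup\nolimits_v|g|+|v|\sup\nolimits_v|g'|\big).
\end{equation}

For $1\leq\ell\leq n$, let $\cV_\ell$ be the partition of $[0,n]$ into
the cylinders of least depth having length at most $\ell$. Their
lengths are comparable to $\ell$. Let $\tau_\ell$ be the function equal
to $\lambda^{t-j(v)}$ on $v\in\cV_\ell$ and to zero outside $[0,n]$.
Scales larger than $n$ are read as $n$. By (\ref{gibbs}) and
(\ref{qtheta}), for $\ell\leq H$ and $V\in\cV_H$,
\begin{equation} \label{scales}
\sum_{v\in\cV_\ell,\,v\subseteq V}\tau_\ell(v)^2\asymp
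(H/\ell)^q\tau_H(V)^2,\qquad
\sum_{v\in\cV_\ell,\,v\subseteq V}\tau_\ell(v)^4\asymp
(H/\ell)^\theta\tau_H(V)^4.
\end{equation}

\subsection{Upper Bounds}

In this subsection $\rho<\lambda<1$, and one of the following holds:
\begin{enumerate}
\item[(a)] $\lambda^2>e^{-\psi(2)}$;
\item[(b)] $T$ is continuous of constant slope $s$, and $\lambda>1/s$.
\end{enumerate}
In both cases $\lambda>e^{-\chi}$. Consequently
\begin{equation} \label{nested}
|u|\lambda^{-j(u)}\leq C|v|\lambda^{-j(v)}\quad\mbox{for cylinders }
u\subseteq v.
\end{equation}
Let $\tau(I)$ be the largest value of $\tau_1$ on $I$.

\begin{lemma} \label{block} Intervals $J$ of length at most $1$ satisfy
$\|Y(J)\|_\infty\lesssim\tau(J)$. Suppose that the cell $I$ holds at
most $R$ cards, and let $A$ be a set of at most $K$ of them. Then
$\|\zeta_A\|_\infty\lesssim\tau(I)$ if $|A|=1$, and
$\|\zeta_A\|_\infty\lesssim\tau(I)^2$ if $|A|\geq2$. \end{lemma}

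\begin{proof} An interval $J$ is a union of boundedly many cylinders of
each depth up to $t$, together with at most two pieces of cylinders of
depth $t$. So the first claim follows from (\ref{basic}) and
(\ref{nested}).

Let $k=|A|$. Given $S$, the positions of the cards in $A$ have a
polynomial density $p$ on the ordered simplex. This polynomial and its
derivatives of order at most $k$ are $\lesssim1$. Positions beyond $n$
do not contribute to $\zeta_A$, so replace $I$ by $I\cap[0,n]$. Let
$I^+$ be the union of the cylinders of depth $t$ meeting $I$.

For $z\in(I^+)^k$, assign to $z_i$ the cylinder of least depth
$j_i\leq t$ which contains $z_i$ and whose closure contains no other
coordinate and no endpoint of $I$. If there is none, assign the
cylinder of depth $j_i=t$. The resulting boxes partition $(I^+)^k$. On
each box apply (\ref{basic}) in the coordinates of the first kind, and
the trivial bound from (\ref{distort}) in the others. This gives
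\[ \|\zeta_A\|_\infty\lesssim\int_{(I^+)^k}\prod_i\lambda^{t-j_i}\,dz
\leq C\int_{(I^+)^k}\prod_i\sum_{z'}\Lambda(z_i,z')\,dz. \]
Here $z'$ runs over the other coordinates and the endpoints of $I$.
Also $\Lambda(z,z')=\lambda^{t-j}\leq1$, where $j\leq t$ is the
greatest depth of a closed cylinder containing both points, and $j=0$
if there is none.

By (\ref{nested}), $\int_{I^+}\Lambda(z,z')\,dz\lesssim\tau(I)$ for
every $z'\in I^+$. This settles $k=1$. In general, expand the product,
so that each coordinate chooses a partner $z'$. If some two coordinates
do not choose each other, we integrate them successively and obtain
$\tau(I)^2$. Such a pair always exists when $k\geq3$. For $k=2$ there
remains $\iint\Lambda^2$. In case (a) this is $\lesssim\tau(I)^2$, by
(\ref{gibbs}) with $p=2$.

For $k=2$ in case (b) we use cancellation. Integration by parts writes
$p(z,z')1_{z<z'}$ as a signed mixture, of total mass $\lesssim1$, of
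indicators of triangles $\{z<z'\}\cap J^2$ with $J\subseteq I$. So
consider the image of one such indicator under $Y\otimes Y$. Its
symmetric part is $\frac12Y(J)\otimes Y(J)$, which is
$\lesssim\tau(I)^2$.

For the antisymmetric part, group the pairs $(z,z')$ by their deepest
common cylinder $u$ of depth at most $t$. Pairs with no common cylinder
form one more group. Each group contributes $\lesssim\tau(I)^2$. Indeed
it either lies in a cylinder of depth $t$, or is a bounded union of
products of intervals. At most two cylinders of each depth meet $J$
without lying in it. For $u\subseteq J$ the branch $h_u$ is affine. The
antisymmetric contribution is then the sign of $h_u'$ times a function
depending only on $j(u)$ and the first and last symbols of $u$. With
these data fixed, the signs alternate from left to right, because
$T^{j(u)}$ is continuous. Thus only $O(t)$ groups survive the
cancellation. \end{proof}

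\begin{prop} \label{locupper} Put $p=\max\{q+1,\frac{q+\theta+1}2,
\frac{2q+\theta-1}2\}$. Then
\[ \limsup_{n\to\infty}\frac{t_n}{\log n}\leq
\max\left\{\frac1\chi,\frac p{2\psi(q)}\right\}. \]
\end{prop}

\begin{proof} Let $t$ be the least integer with $t\geq t_0$ and
$n^p\lambda^{4t}\leq1$. By (\ref{close}) it suffices to prove that
$\cN_t\lesssim1$. A cylinder in $\cV_U$ has depth at most
$(1/\chi+\eps)\log(n/U)+C$. The resulting bound on $\log(U^p\tau_U^4)$
is affine in $\log U$, and is at most $C$ at both $U=1$ and $U=n$.
Hence
\begin{equation} \label{hot}
U^p\max\tau_U^4\leq C\qquad(1\leq U\leq n).
\end{equation}

Fix the starting point $x$, and define the local averages
\[ \mu_\ell(a)=a^{-1/2}\int_{|z-x-a|\leq5R\sqrt a}\tau_\ell(z)^2\,dz.
\]
Write $a\sim U$ for $U\leq a<2U$. By (\ref{scales}) and (\ref{hot}),
\begin{equation} \label{onesum}
\sum_{a\sim U}\mu_{\sqrt U}(a)\lesssim U^{(q+1)/2}\max\tau_U^2
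\lesssim1.
\end{equation}
We claim also that for $1\leq G\leq U$,
\begin{equation} \label{twosum}
\sum_{a\sim U}\ \sum_{0\leq g<2G}\mu_{\sqrt G}(a)\mu_{\sqrt G}(a+g)
\lesssim1.
\end{equation}
To see this, put $H=\max(G,\sqrt U)$ and divide the labels into
intervals of length $H$. Let $Z$ be the integral of $\tau_{\sqrt G}^2$
over the positions relevant to one such interval. These positions fill
an interval of length $\lesssim H$. If $G\geq\sqrt U$, the relevant
averages have sum $\lesssim Z$. If $G<\sqrt U$, each is $\lesssim Z/H$.
In both cases the interval contributes $\lesssim(G/H)Z^2$. Applying
both parts of (\ref{scales}), the left side of (\ref{twosum}) is
\[ \lesssim\frac GH\,G^{1-q}H^{2q}(U/H)^\theta\max\tau_U^4
=G^{2-q}H^{2q-1-\theta}U^\theta\max\tau_U^4. \]
This is largest at one of $G=U,\sqrt U,1$. The exponents of $U$ at
these three points are the three numbers defining $p$. So (\ref{hot})
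proves (\ref{twosum}).

Split $\zeta_a$ into the entry $\zeta_{\{a\}}$ and the remainder
$\zeta_a^+$. By Lemma \ref{block}, part 3 of Lemma \ref{local}, and
(\ref{size}), both $e_a$ and $\|\zeta_a^+\|$ are
$\lesssim\sum\tau(I)^2$ up to negligible errors. The sum is over the
cells of the cards in $[a,a+R)$. Since $\gamma_b\leq Cb^{-1/2}$, both
have mean $\lesssim\sum_{a\leq b<a+R}\mu_1(b)$, again up to negligible
errors. Now (\ref{twosum}) with $G=1$ gives $\Delta\lesssim1$. The
nonnegative case of Lemma \ref{tails}, applied to $\|\zeta_a^+\|$,
similarly gives $N(\zeta^+)\lesssim1$.

It remains to bound the norm of the sequence $\zeta_{\{a\}}$. The
labels $a\leq R$ may be discarded by (\ref{schatten}). Pairs of labels
less than $2R$ apart contribute $\lesssim\Delta$. By (\ref{factor}), we
need only sum $\|f_{\{a,a+g\}}\|_2^2$ over $a>R$ and $g\geq2R$.

The two positions have density $\gamma_a(z-x)\gamma_g(z'-z)$. This is
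$O((ag)^{-1/2})$. Differentiating in $z$ divides the bound by
$\ell=\sqrt{\min(a,g)}$, and differentiating in $z'$ divides it by
$\sqrt g$. The density and these derivatives are smaller than any power
of $1/n$ unless $|z-x-a|\leq R\sqrt a$ and $|z'-z-g|\leq R\sqrt g$.
Apply (\ref{basic}) in each variable on the boxes of
$\cV_\ell\times\cV_{\sqrt g}$, and then use Cauchy--Schwarz. Up to a
negligible error,
\[ \|f_{\{a,a+g\}}\|_\infty^2\lesssim\mu_\ell(a)\,\mu_{\sqrt g}(a+g).
\]
The sum over $g\leq a$ is $\lesssim1$ by (\ref{twosum}). The sum over
$g>a$ is $\lesssim1$ by (\ref{onesum}). \end{proof}

\subsection{Lower Bounds}

The first step is to show that a resonance is visible inside every
cylinder.

\begin{lemma} \label{visible} Suppose that $\rho>e^{-\chi}$. There is a
constant $i_0$ such that every cylinder $v$ of depth at most $t-i_0$
contains a cylinder $u$, of depth at most $j(v)+i_0$, with
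\[ \|Y(u)\|_2\geq n^{-o(1)}|v|\rho^{t-j(v)}. \]
\end{lemma}

\begin{proof} We work first on the undilated interval. There is a
nonzero continuous functional $\nu$ on $\cB_1^1$ with $\nu L=\alpha\nu$,
$|\alpha|=\rho$, and $\nu(1)=0$. Extend it to functions which are $C^1$
on each cylinder of depth $j$ by setting $\nu(f)=\alpha^{-j}\nu(L^jf)$.

Let $h$ be a positive $C^1$ function on $\overline{P_i}$. We claim that
$\nu(h1_u)\neq0$ for some cylinder $u\subseteq P_i$. Suppose not, and
let $g$ be $C^1$ on a cylinder $u_0\subseteq P_i$. On each $u\subseteq
u_0$ of depth $j$, subtract the multiple of $h$ agreeing with $g$ at
one point. The image of the remainder under $L^j$ has $C^1$ norm
$O(|u|^2)$. Therefore $|\nu(g1_{u_0})|\leq C\rho^{-j}\max_{j(u)=j}|u|$,
which tends to zero. By the mixing assumption, the images of such
functions $g1_{u_0}$ under $L^{j(u_0)}$ span $\cB_1^1$. So $\nu=0$, a
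contradiction.

By (\ref{distort}), the normalized derivatives $|h_v'|/|v|$ lie in a
compact set of positive $C^1$ functions. So finitely many cylinders $u$
serve for all of them, with a uniform lower bound on $|\nu(h1_u)|$.
Pulling back to $v$ and dilating gives a cylinder $u\subseteq v$ with
$\|Y(u)\|_{C^1}\geq C^{-1}|v|\rho^{t-j(v)}$.

The spectral radius of $L$ on the mean zero functions in $\cB_1^2$ is
at most $\rho$. Hence $\|Y(u)\|_{C^2}\leq n^{o(1)}|v|\rho^{t-j(v)}$. The
interpolation inequality $\|f\|_{C^1}\leq
C\|f\|_2^{2/5}\|f\|_{C^2}^{3/5}$ completes the proof. \end{proof}

\begin{prop} \label{loclower} The quantity $\liminf t_n/\log n$ is at
least each of the following numbers, under the stated hypothesis.
\begin{enumerate}
\item $\frac{q+1}{2\psi(q)}$ with $\lambda=\rho$, if
$\rho^2>e^{-\psi(2)}$.
\item $\frac{2q+\theta-1}{4\psi(q)}$ with $\lambda=\rho$, if
$\rho^2>e^{-\psi(2)}$, or if $T$ has constant slope $s$ and
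$\rho>1/s$.
\item $\frac{\theta+3}{4\psi(2)}$ with $\lambda=e^{-\psi(2)/2}$, if $T$
is increasing.
\item $\frac5{4\log s}$, if $T$ has constant slope $s$.
\end{enumerate}
\end{prop}

\begin{proof} Take $t=t^*$ and $x=0$. By (\ref{after}) and the
definition of $t^*$, both $B_t$ and $\Delta$ are at most $C\xi^{24}$.
In each case we bound one of them from below. The claim then follows
from (\ref{close}) on letting $\eps\to0$. When $\lambda=\rho$, the
estimate (\ref{basic}) and the first claim of Lemma \ref{block} hold
with an extra factor $n^{o(1)}$.

For part 1, put $\ell=n^{1/2+\eps}$. In each $v\in\cV_\ell$ contained
in $[n/2,n]$, choose $u$ by Lemma \ref{visible}. By (\ref{scales}),
\[ \sum_u\|Y(u)\|_2^2\geq n^{-o(1)}\ell^{2-q}n^q\rho^{2t}
=n^{1+q/2+\eps(2-q)-o(1)}\rho^{2t}. \]
Let $g_u=\sum\gamma_a$, summed over the integers $a\in u$. Then
$Y(g_u)=\sum_{a\in u}f_{\{a\}}$. The function $g_u$ lies between $0$
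and $1$ and has derivative $O(n^{-1/2})$. It differs from $1_u$ by less
than any power of $1/n$, except within $R\sqrt n$ of the ends of $u$.
Applying (\ref{basic}) on $\cV_{\sqrt n}$ gives
\[ \sum_u\|Y(g_u-1_u)\|_2^2\leq n^{1+q/2+o(1)}\rho^{2t}. \]
Since $q<2$, this error has lower order. By Cauchy--Schwarz,
\[ B_t\geq\sum_a\|f_{\{a\}}\|_2^2\geq n^{(q+1)/2-\eps}\rho^{2t}. \]

For part 2, put $\ell=n^\eps$. Fix $V\in\cV_{\sqrt n}$ contained in
$[n/2,n]$, and put $Z=n^{q/2}\tau_{\sqrt n}(V)^2$. In each
$v\in\cV_\ell$ contained in $V$, choose $u$ by Lemma \ref{visible}.
Then $\sum_u\|Y(u)\|_2^2\geq n^{-o(1)}\ell^{2-q}Z$. Each $u$ consists
of $\lesssim\ell$ whole cells and two end pieces. By Lemma \ref{block}
and (\ref{scales}), the squared norms of the end pieces total at most
$n^{o(1)}Z$. In constant slope $\tau_1$ is constant up to a bounded
factor, and this improves to $n^{o(1)}Z/\ell$. We have $q<2$ under the
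first hypothesis and $q<3$ under the second. So the end pieces have
lower order, and for every placement of the cells
\[ \sum_{I\subseteq V}\|Y(I)\|_2^2\geq\ell^{-3}Z. \]
For an integer $a\in V$, card $a$ is alone in a given cell $I\subseteq
V$ with probability $\gtrsim n^{-1/2}$. In that event
$e_a\geq\|Y(I)\|_2^2$, unless one of the following blocks is large,
which has conditional probability $o(1)$. Hence $\E_0e_a\gtrsim
n^{-1/2}\ell^{-3}Z$. Summing squares over $a$ and $V$ gives
\[ \Delta\gtrsim n^{q+(\theta-1)/2-6\eps}\rho^{4t}. \]

For part 3, note that two cards in the same cylinder of depth $t$ keep
their order. Thus the density of $(y_a,y_{a+1})$ jumps across the
diagonal at $(y,y)$ by
\[ \sum_v\big(nh_v'(y)\big)^2\gamma_a\big(nh_v(y)\big), \]
summed over the inverse branches of $T^t$ defined at $y$. The component
$f_{\{a,a+1\}}$ has the same jump. Take $a\in V$ as in part 2, so that
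$\gamma_a\geq n^{-1/2}/C$ on $V$. Integrating the jump over $y$ and
using (\ref{gibbs}) gives
\[ \|f_{\{a,a+1\}}\|_\infty\geq C^{-1}n^{-1/2}\sum_{v\subseteq V,\,
j(v)=t}|v|^2\asymp\sqrt n\,\tau_{\sqrt n}(V)^2. \]
By (\ref{scales}), $B_t\geq C^{-1}n^{(\theta+3)/2}e^{-2\psi(2)t}$.

For part 4, take $n/4\leq a\leq n/2$. Consider the four limits of the
density of $(y_a,y_{a+1},y_{a+2})$ at $(y,y,y)$, according to the signs
of the two successive differences. Add the two limits with equal signs
and subtract the other two. All terms cancel except those with the
three cards in one cylinder of depth $t$. Whatever the orientations,
what remains is $\sum_v|nh_v'(y)|^3\gamma_a(nh_v(y))$. Its integral
over $y$ has order $(ns^{-t})^2$. Some nonconstant component of the
density therefore has uniform norm at least $C^{-1}(ns^{-t})^2$. Thus
$B_t\geq C^{-1}n^5s^{-4t}$. \end{proof}

\noindent{\sc Proof of Theorem \ref{increasing}:} Apply Proposition
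\ref{locupper} in case (a), and let $\lambda$ decrease to
$\max(\rho,e^{-\psi(2)/2})$. Since $q\leq2$, one has $2q+\theta-1\leq
q+\theta+1$. When $q=2$, concavity of $\psi$ gives $\theta\geq3$, so
$p=(\theta+3)/2$. This proves the upper bounds. The lower bounds are
(\ref{close}) and parts 1--3 of Proposition \ref{loclower}. $\Box$
\vspace{2ex}

\noindent{\sc Proof of Theorem \ref{slope}:} Here $\chi=\log s$ and
$\psi(q)=(q-1)\log s$, so that $\theta=2q-1$. On piecewise constant
functions, $L$ has the nonzero eigenvalues of $\Gamma/s$. The
derivative of $L^jf$ is $O(s^{-j})\sup|f'|$. Hence
$\max(\rho,1/s)=s^{\kappa-1}$, and this value of $\lambda$ corresponds
to $q=3-2\kappa$.

If $T$ is increasing, then Theorem \ref{increasing} applies with
$q=\min(2,3-2\kappa)$ and $\theta\leq q+1$. It gives
$t_n/\log_sn\to(q+1)/(2q-2)$, which is the first formula.

If $T$ is continuous, apply Proposition \ref{locupper} in case (b), and
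let $\lambda$ decrease to $s^{\kappa-1}$. Then $p$ tends to
$\max(q+1,2q-1)$ with $q=3-2\kappa$, which gives the upper bound in the
second formula. The matching lower bound is part 1 of Proposition
\ref{loclower} if $\kappa>1/2$, part 2 if $0<\kappa\leq1/2$, and part 4
if $\kappa=0$. $\Box$

\end{document}
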